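\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\newcommand{\avint}{\Xint-}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
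\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Elliptic systems and uniform rectifiability]
{The $L^p$-Dirichlet problem for elliptic systems and uniform rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35J47, 35J57, 28A75. Secondary: 35R35, 42B20, 42B37.}
\keywords{Elliptic system, Lam\'e system, complex coefficients, Dirichlet problem,
Carleson measure estimate, area function, uniform rectifiability}

\begin{abstract}
Let $L$ be a second-order, homogeneous, strongly elliptic system with constant complex
coefficients, and let $\Omega\subset\R^n$ be an open set with interior corkscrews and
Ahlfors regular boundary. We prove that if the Dirichlet problems for $L$ and for its
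transpose are solvable in $L^p$ for some finite $p$, then $\partial\Omega$ is uniformly
rectifiable. The same conclusion holds if bounded null-solutions satisfy Carleson measure
estimates. For real symmetric systems, such as the Lam\'e system, it follows that the
Carleson measure estimate and the area function estimate each characterize uniform
rectifiability when $n\geq 3$. This extends to systems the theorems of
Hofmann--Le--Martell--Nystr\"om and of Garnett--Mourgoglou--Tolsa on harmonic functions.
The proof uses no maximum principle, no positivity, and no monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

Fix integers $n\geq2$ and $M\geq1$, along with matrices $A_{rs}\in\mathbb C^{M\times M}$,
$1\leq r,s\leq n$. Summing over repeated indices, we set
\begin{equation}\label{L}
Lu:=A_{rs}\partial_r\partial_su,\qquad L^\top u:=A_{rs}^\top\partial_r\partial_su .
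\end{equation}
The system $L$ is {\tt weakly elliptic} if $\det(A_{rs}\xi_r\xi_s)\neq0$ for
$\xi\in\R^n\setminus\{0\}$. It is {\tt strongly elliptic} if, for some $c_o>0$,
\begin{equation}\label{LH}
{\rm Re}\,\big[\xi_r\xi_s\,A_{rs}\eta\cdot\overline\eta\,\big]\geq c_o|\xi|^2|\eta|^2,
\qquad\forall\,\xi\in\R^n,\ \ \forall\,\eta\in\mathbb C^M .
\end{equation}
Here and below the dot product is bilinear.

For strongly elliptic $L$, Martell, D.~Mitrea, I.~Mitrea and M.~Mitrea solved the
$L^p$-Dirichlet problem in the upper-half space in \cite{K-MMMM}, and they identified the
generator of the resulting Poisson semigroup in \cite{MMMM}. In \cite[\S6]{MMMM} they
carried the theory over to graph Lipschitz domains, under hypotheses which include the
solvability of the Dirichlet problem and an area function estimate. Sufficient geometric
conditions for these two properties can be found in \cite{DKPV}, \cite{HMM2}, \cite{M5}.
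In all of these works the boundary is uniformly rectifiable. Our purpose is to show that
it has to be.

Throughout, $\Omega\subset\R^n$ is open, and we write
\[
\Sigma:=\partial\Omega,\quad\sigma:=\HH|_\Sigma,\quad\delta:=\dist(\cdot,\Sigma),\quad
\Delta(x,r):=\Sigma\cap B(x,r).
\]
We assume that $\Sigma$ is {\tt Ahlfors regular} and that $\Omega$ has
{\tt interior corkscrews}. This means that $\diam\Sigma>0$ and that, for some $C_0\geq1$,
all $x\in\Sigma$ and all $0<r<\diam\Sigma$,
\begin{equation}\label{geom}
\begin{gathered}
C_0^{-1}r^{n-1}\leq\sigma(\Delta(x,r))\leq C_0r^{n-1},\\
\Omega\cap B(x,r)\mbox{ contains a ball of radius }r/C_0 .
\end{gathered}
\end{equation}
No connectivity is assumed. For instance, $\Omega$ may be the complement of any closed
Ahlfors regular set. Uniform rectifiability is understood in the sense of David and Semmes
\cite{DS}: each $\Delta(x,r)$ has a fixed proportion of its measure in the image of an
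$(n-1)$-dimensional ball of radius $r$ under a map with a fixed Lipschitz constant.

With $\Gamma(x):=\{X\in\Omega:|X-x|<2\delta(X)\}$, the nontangential maximal function and
the area function are
\[
\NN u(x):=\sup_{\Gamma(x)}|u|,\qquad
\mathcal A(\nabla u)(x):=\Big(\int_{\Gamma(x)}|\nabla u|^2\,\delta^{2-n}\,dX\Big)^{1/2},
\qquad x\in\Sigma .
\]
Let $\dot W^{1,2}_0(\Omega)$ be the completion of $\mathscr C^\infty_0(\Omega)$ in the norm
$\|\nabla\cdot\|_{L^2}$. If $L$ is strongly elliptic and $\phi$ is a compactly supported
Lipschitz function in $\R^n$, the Lax--Milgram lemma gives a unique
$u_\phi\in\phi+\dot W^{1,2}_0(\Omega)$ with $Lu_\phi=0$ in $\Omega$. We say that
$(D_p)$ {\tt is solvable} for $L$ if
\begin{equation}\label{Dp}
\|\NN u_\phi\|_{L^p(\sigma)}\leq C\|\phi\|_{L^p(\sigma)}\quad\mbox{for all such }\phi .
\end{equation}
We say that $L$ satisfies the {\tt Carleson measure estimate} if
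\begin{equation}\label{CME}
\int_{\Omega\cap B(x,r)}|\nabla u|^2\,\delta\,dX\leq Cr^{n-1},\qquad
x\in\Sigma,\quad 0<r<\diam\Sigma,
\end{equation}
whenever $Lu=0$ and $|u|\leq1$ in $\Omega$. By Chebyshev's inequality this implies the
{\tt weak Carleson estimate}: for each $\eps>0$ there is $C_\eps$ such that, for the same
$u,x,r$,
\begin{equation}\label{WC}
\int_{\{X\in\Omega\cap B(x,r):\ \delta(X)|\nabla u(X)|>\eps\}}\frac{dX}{\delta(X)}
\leq C_\eps\,r^{n-1}.
\end{equation}

For harmonic functions, the geometric meaning of these properties is known.

\begin{theorem}[\cite{HLMN}, \cite{MT}; \cite{HMM1}, \cite{GMT}]\label{T-harm}
Let $n\geq3$, let $L$ be the Laplacian, and assume \eqref{geom}. If $(D_p)$ is solvable for
some $p\in(1,\infty)$, then $\Sigma$ is uniformly rectifiable. Moreover, \eqref{CME} holds
if and only if $\Sigma$ is uniformly rectifiable.
\end{theorem}

The first assertion was proved earlier for uniform domains in \cite{HMU}, and it was
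completed to a characterization of solvability in \cite{AHMMT}. There are versions for the
$p$-Laplacian \cite{HLMN} and for real scalar operators with variable coefficients
\cite{AGMT}, \cite{BH}, \cite{HMMTZ}; see also the survey \cite{To2}. All these arguments
go through elliptic measure and a positive Green function, so they depend on the maximum
principle and on Harnack's inequality. These tools are not available for the Lam\'e system,
or even for one equation with complex coefficients. To our knowledge, the necessity of
uniform rectifiability has not been established for such operators. Our main results
establish it.

\begin{theorem}\label{T-D}
Let $L$ be strongly elliptic and let $\Omega\subset\R^n$, $n\geq2$, satisfy \eqref{geom}.
Suppose that $(D_{p_1})$ is solvable for $L$ and $(D_{p_2})$ is solvable for $L^\top$, for
some $p_1,p_2\in(1,\infty)$. Then $\partial\Omega$ is uniformly rectifiable.
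\end{theorem}

\begin{theorem}\label{T-C}
Let $L$ be weakly elliptic and let $\Omega\subset\R^n$, $n\geq2$, satisfy \eqref{geom}.
Suppose that $L$ and $L^\top$ satisfy the Carleson measure estimate \eqref{CME}, or merely
the weak estimate \eqref{WC}. Then $\partial\Omega$ is uniformly rectifiable.
\end{theorem}

When $L^\top=L$ there is only one hypothesis. This is so for every scalar operator with
constant complex coefficients, and for the Lam\'e system
\begin{equation}\label{Lame}
Lu=\mu\Delta u+(\lambda+\mu)\nabla\dv u,\qquad\mu>0,\quad2\mu+\lambda>0 .
\end{equation}
Combining our theorems with \cite{AHMNT} and \cite{HMM2}, we obtain the following.

\begin{corollary}\label{C-main}
Let $n\geq3$, let $L=L^\top$ be strongly elliptic, and assume \eqref{geom}.
\begin{enumerate}
\item[(i)] If $\Omega$ is a uniform domain and $(D_p)$ is solvable for $L$ for some
$p\in(1,\infty)$, then $\Omega$ is a chord-arc domain.
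\item[(ii)] If $L$ has real coefficients, as in \eqref{Lame}, the following are equivalent:
\begin{enumerate}
\item[(a)] $\partial\Omega$ is uniformly rectifiable;
\item[(b)] $\|\mathcal A(\nabla u)\|_{L^2(\sigma)}\leq C\|\NN u\|_{L^2(\sigma)}$ whenever
$Lu=0$ in $\Omega$;
\item[(c)] $L$ satisfies the Carleson measure estimate \eqref{CME};
\item[(d)] $L$ satisfies the weak Carleson estimate \eqref{WC}.
\end{enumerate}
\end{enumerate}
\end{corollary}

The converse of Theorem~\ref{T-D} is false already for the Laplacian \cite{BJ}. For
nonsymmetric systems we do not know whether the hypothesis on $L^\top$ can be dropped.

Here is the plan of the proof. If $\Sigma$ is not uniformly rectifiable, it contains many
widely separated layers of dyadic cubes near which no hyperplane stays close to $\Sigma$.
We study functions $W$ which vanish outside $\Omega$ and for which $LW$ is a measure. Three
steps replace the use of positivity.

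First, above such layers $\nabla W$ is controlled by the density of $LW$
(Proposition~\ref{P-slope}). Otherwise the zero set of $W$, which contains $\Sigma$, would
largely lie on a Lipschitz graph. Second, by duality, each hypothesis says that dipoles
placed along $N$ layers can be cancelled by a measure whose effective mass is $o(N)$
(Proposition~\ref{P-bal}). A bilinear Rellich identity then shows that all the functions
in question are almost affine across $\Sigma$ on most layers (Proposition~\ref{P-quiet}).
Third, an upcrossing argument shows that in this situation the cancelling measure must have
mass comparable to $N$, which is a contradiction.

Several ideas are borrowed. The reduction to layers is as in \cite{DS} and \cite{NTV}. The
observation that a locally affine Green function produces a half-space is central in
\cite{HLMN}. Bounded solutions which oscillate at many scales are used in \cite{KKPT} and
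\cite{GMT}, where they are built from elliptic measure.

In \S\ref{S-2} we gather the background material. The gradient bound is proved in
\S\ref{S-3}, and Theorems~\ref{T-D} and \ref{T-C} are proved together in \S\ref{S-4}.
The area function and Corollary~\ref{C-main} are treated in \S\ref{S-5}.

\section{Analytical and geometric tools}\label{S-2}

From now on $L$ is weakly elliptic and \eqref{geom} holds. Everything we prove for $L$
applies to $L^\top$ as well. The constants $c,C$ depend only on $n$, $L$, $C_0$ and the
exponents and constants in \eqref{Dp} or \eqref{WC}, unless we indicate otherwise.

The system $L$ has a fundamental solution $E=E^L$ which is even and real-analytic in
$\R^n\setminus\{0\}$, and $(E^L)^\top=E^{L^\top}$. It is homogeneous of degree $2-n$, except
for a constant matrix times $\ln|x|$ when $n=2$. See \cite{DM} or
\cite[Theorem~2.1]{MMMM}. We use two standard consequences. If $LW$ is bounded in
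$B=B(X,r)$, then $W\in\mathscr C^1(B)\cap W^{2,2}_{\rm loc}(B)$ and
\begin{equation}\label{interior}
|\nabla W(X)|\leq C\avint_B|\nabla W|+Cr\|LW\|_{L^\infty(B)} .
\end{equation}
Also, there is a matrix-valued $\Psi\in\mathscr C_0^\infty(B(0,1/4))$ such that
\begin{equation}\label{mean}
u(Y)=\int t^{-n}\Psi\Big(\frac{Z-Y}{t}\Big)u(Z)\,dZ\quad\mbox{if }Lu=0\mbox{ in }B(Y,t).
\end{equation}

Since $\sigma(B(y,r))\leq Cr^{n-1}$ for all balls, restriction to $\Sigma$ extends to a
continuous map $\Tr:W^{1,1}_{\rm loc}(\R^n)\to L^1_{\rm loc}(\sigma)$; see
\cite[\S5.12]{Zi}. Together with Poincar\'e's inequality this gives
\begin{equation}\label{trace}
\int_{\Delta(x,r)}\Big|\Tr f-\avint_{B(x,2r)}f\Big|\,d\sigma\leq C\int_{B(x,2r)}|\nabla f| .
\end{equation}
In particular, if $\Tr f=0$, $x\in\Sigma$ and $r<\diam\Sigma$, then
\begin{equation}\label{poinc}
\int_{B(x,2r)}|f|\leq Cr\int_{B(x,2r)}|\nabla f| .
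\end{equation}

By a {\tt Lipschitz graph} we mean a rotated graph of a $1$-Lipschitz function on
$\R^{n-1}$. The next result is the weak-type form of the theorem of Coifman, McIntosh and
Meyer.

\begin{theorem}[\cite{CMM}, {\cite[Chapter~2]{To}}]\label{T-CMM}
For a finite $\mathbb C^M$-valued measure $\mu$ in $\R^n$, set
\[
T_*\mu(z):=\sup_{r>0}\Big|\int_{|z-y|>r}\nabla E(z-y)\,d\mu(y)\Big| .
\]
Then $\HH(\{z\in\Gamma:T_*\mu(z)>t\})\leq C|\mu|(\R^n)/t$ for every Lipschitz graph $\Gamma$
and every $t>0$. The same bound holds for $\sup_{r>0}r^{1-n}|\mu|(B(z,r))$.
\end{theorem}

Let $\D$ be a system of dyadic cubes on $\Sigma$ (see \cite{Ch}, \cite{DS}), restricted to
the generations with $\ell(Q)\leq\frac1{10}\diam\Sigma$. Each generation partitions $\Sigma$,
the generations are nested, and the side length $\ell(Q)$ is halved at each step. Each
$Q$ has a center $x_Q$ with $\Delta(x_Q,c\ell(Q))\subset Q\subset\Delta(x_Q,\ell(Q))$.
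Moreover, there is $\gamma>0$ such that, for $0<s<1$,
\begin{equation}\label{thin}
\sigma(Q\setminus Q^s)\leq Cs^\gamma\sigma(Q),\quad\mbox{where }
Q^s:=\{x\in Q:\dist(x,\Sigma\setminus Q)\geq s\ell(Q)\}.
\end{equation}
A family of cubes is {\tt Carleson with constant} $C^*$ if, for every $Q_0\in\D$, the
measures of its members descending from $Q_0$ add up to at most $C^*\sigma(Q_0)$.

\begin{theorem}[{\cite[Part II, Chapter 3]{DS}}]\label{T-DS}
For $\eps>0$, let $\mathcal B_\eps$ be the set of $(x,t)\in\Sigma\times(0,\diam\Sigma)$ for
which there is no union of hyperplanes $Y$ such that $\dist(\cdot,Y)\leq\eps t$ on
$\Delta(x,t)$ and $\delta\leq\eps t$ on $Y\cap B(x,t)$. If
$\one_{\mathcal B_\eps}\,d\sigma\,dt/t$ is a Carleson measure for every $\eps>0$, then
$\Sigma$ is uniformly rectifiable.
\end{theorem}

Given $\kappa\in(0,1/10)$, call $Q\in\D$ {\tt $\kappa$-bad} if there is no hyperplane $\Pi$
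with
\begin{equation}\label{bad}
\Pi\cap B(x_Q,3\ell(Q))\neq\emptyset\quad\mbox{and}\quad
\delta\leq\ell(Q)\ \mbox{ on }\ \Pi\cap B(x_Q,\ell(Q)/\kappa).
\end{equation}

\begin{lemma}\label{L-bad}
{\rm(i)} If the $\kappa$-bad cubes form a Carleson family for every $\kappa$, then $\Sigma$
is uniformly rectifiable.

{\rm(ii)} Let $\Gamma$ be a Lipschitz graph, $x_0\in\Sigma$ and $r_0>0$. The $\kappa$-bad
cubes $Q$ with $\ell(Q)\leq r_0$, $|x_Q-x_0|\leq2r_0$ and
$B(x_Q,2\ell(Q))\cap\Gamma\cap\Sigma\neq\emptyset$ satisfy
$\sum\sigma(Q)\leq C_\kappa r_0^{n-1}$.
\end{lemma}

\begin{proof}
(i) Let $\eps<1/10$ and $\kappa=\eps/24$. Given $(x,t)$, consider the cubes which meet
$\Delta(x,t)$ and have $\eps t/8<\ell(Q)\leq\eps t/4$. If none of them is bad, the union of
their hyperplanes shows that $(x,t)\notin\mathcal B_\eps$. Each bad cube $Q$ therefore
accounts for a part of $\mathcal B_\eps$ of measure at most $C_\eps\sigma(Q)$, and
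Theorem~\ref{T-DS} applies.

(ii) Write $\ell=\ell(Q)$ and pick $z_Q\in B(x_Q,2\ell)\cap\Gamma\cap\Sigma$. Since $Q$ is
bad, one of two things happens. The first is that $\delta>\ell/2$ at some point of
$\Gamma\cap B(z_Q,3\ell/\kappa)$. Then $\ell/4\leq\delta\leq4\ell/\kappa$ on a piece of
$\Gamma\cap B(z_Q,4\ell/\kappa)$ of measure at least $c\ell^{n-1}$, and these pieces have
overlap at most $C_\kappa$. The second is that every hyperplane through $z_Q$ contains a
point of $B(z_Q,2\ell/\kappa)$ at distance more than $\ell/2$ from $\Gamma$. Such cubes
satisfy the required bound because Lipschitz graphs obey the bilateral weak geometric
lemma; see \cite[Part I, Chapter 2]{DS}.
\end{proof}

\begin{lemma}\label{L-layers}
Let $N_*\in\mathbb N$ and $\tau\in(0,1)$. There is $C^*=C^*(N_*,\tau)$ with the following
property. If the $\kappa$-bad cubes are not Carleson with constant $C^*$, then there are
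$\F_0=\{Q_0\}\subset\D$ and finite families $\F_1,\dots,\F_{N_*}$, each consisting of
pairwise disjoint $\kappa$-bad cubes, such that:
\begin{enumerate}
\item[(1)] for each $Q\in\F_j$, $j\geq1$, there is $P\in\F_{j-1}$ with
$\ell(Q)\leq\tau\ell(P)$ and $\Delta(x_Q,\ell(Q)/\tau)\subset P$;
\item[(2)] the union $F$ of the cubes in $\F_{N_*}$ satisfies
$\sigma(Q_0\setminus F)\leq\tau\sigma(Q_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be a large integer. Suppose that in every cube $Q_0$ a proportion $\tau/3$ of the
points lie in at most $kN_*$ bad subcubes of $Q_0$. By iteration, the number of bad subcubes
containing a point then has an exponentially decaying distribution, so the bad cubes are
Carleson with a constant $C^*(k,N_*,\tau)$. Hence we may pick $Q_0$ where this fails.

Let $\F_j$ consist of the bad subcubes of $Q_0$ having exactly $jk$ bad proper ancestors
within $Q_0$. Remove the cubes which violate (1), together with their descendants. By
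\eqref{thin}, this costs a measure at most $CN_*(2^{-k}/\tau)^\gamma\sigma(Q_0)$, which is
less than $\tau\sigma(Q_0)/3$ for large $k$. Finally, pass to finite subfamilies.
\end{proof}

We next introduce the functions which play the role of Green potentials. Let $\Phi$ be a
$\mathbb C^M$-valued Radon measure carried by $\overline\Omega$ and given in $\Omega$ by a
locally bounded function. Let $\Phi^*$ be the positive measure which equals $|\Phi|$ on
$\Sigma$ and has density $\|\Phi\|_{L^\infty(B(X,\delta(X)/2))}$ at $X\in\Omega$. Thus
$|\Phi|\leq\Phi^*$. Set
\[
\|\Phi\|_*:=\int(1+|y|)^{1-n}\,d\Phi^*(y).
\]
We denote by $\G(L)$ the class of $W\in W^{1,1}_{\rm loc}(\R^n)$ such that
\begin{equation}\label{class}
W=0\mbox{ a.e.\ outside }\Omega,\quad\Tr W=0,\quad
\avint_{B(0,R)}|W|=o(R)\mbox{ as }R\to\infty,
\end{equation}
and such that the distribution $LW$ in $\R^n$ is a measure of the above kind with
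$\|LW\|_*<\infty$. By Poincar\'e's inequality, the last condition in \eqref{class} holds if
the mean of $|\nabla W|$ over $B(0,R)$ tends to zero.

\begin{lemma}\label{L-rep}
Let $W\in\G(L)$ and $\Phi=LW$. Then $\nabla W=\nabla E*\Phi$. Moreover,
$\int u\cdot d\Phi=0$ whenever $u=E^\top*(h\sigma)$, with $h$ bounded, compactly supported,
and $\int h\,d\sigma=0$.
\end{lemma}

\begin{proof}
Let $U$ be smooth, with $L^\top U$ compactly supported and
$|U|+|y||\nabla U|=O(|y|^{1-n})$. Cutting $U$ off at distance $R$ creates an error of at
most $CR^{-n-1}\int_{B(0,2R)}|W|$, which tends to zero. Hence
$\int U\cdot d\Phi=\int W\cdot L^\top U$. For the first claim take
$U=E^\top*\partial_k\psi$, with $\psi\in\mathscr C_0^\infty$. For the second, let $U$ be a
mollification of $u$ and use $\Tr W=0$.
\end{proof}

Let $\Lambda\geq1$ and $Q\in\D$. We set
\[
U_Q:=\{X\in\Omega\cap B(x_Q,\Lambda\ell(Q)):\delta(X)>\ell(Q)/\Lambda\}.
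\]
These sets have overlap at most $C_\Lambda$. A {\tt $\Lambda$-atom} for $Q$ is a function
\begin{equation}\label{atom}
g=\dv H,\quad\mbox{where }H\in\mathscr C_0^\infty(U_Q,\mathbb C^{M\times n})
\mbox{ and }|H|+\ell(Q)|\dv H|\leq1 .
\end{equation}
Atoms have integral zero, and $|\int g\cdot u|\leq\int_{U_Q}|\nabla u|$. We call $Q$
{\tt $\theta$-quiet} for a function $V$ if, for some constant matrix $K$,
\begin{equation}\label{quiet}
\avint_{B(x_Q,2\ell(Q))}|\nabla V-K|\leq\theta .
\end{equation}

\begin{lemma}\label{L-compact}
Given $\kappa,\lambda,\theta$, there is $\Lambda$ with the following property. Let
$V\in\G(L)$, and let $Q$ be a $\kappa$-bad cube with $\ell:=\ell(Q)<\Lambda^{-1}\diam\Sigma$.
Suppose that
\begin{equation}\label{growth}
\avint_{B(x_Q,\rho)}|\nabla V|+\rho^{1-n}|LV|(B(x_Q,\rho))\leq\lambda
\quad\mbox{for }\ell\leq\rho\leq\Lambda\ell,
\end{equation}
and that $|\int g\cdot\partial_kV|\leq\ell^{n-1}/\Lambda$ for all $k$ and all
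$\Lambda$-atoms $g$ for $Q$. Then $Q$ is $\theta$-quiet for $V$.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $\Omega_j,V_j$ with the same $C_0$ and with $\Lambda=j$.
Rescale so that $x_Q=0$ and $\ell=1$. By \eqref{growth} and \eqref{poinc}, the sequence
$V_j$ is bounded in $W^{1,1}_{\rm loc}$. In each ball $B$, the gradient $\nabla V_j$ is the
sum of $\nabla E*(\one_BLV_j)$ and a null-solution bounded in $L^1(B)$. Hence, along a
subsequence, $V_j\to V$ in $W^{1,1}_{\rm loc}$. We may also assume that the distance
functions $\delta_j$ converge locally uniformly to
$\delta_\infty=\dist(\cdot,\Sigma_\infty)$, where $\Sigma_\infty$ is closed and contains $0$.
It suffices to show that $V$ is affine in $B(0,3)$.

Ahlfors regularity gives
\begin{equation}\label{mink}
|B(z,\rho)\cap\{\delta_\infty<s\}|\approx s\rho^{n-1},\qquad z\in\Sigma_\infty,\quad0<s<\rho .
\end{equation}
In particular, $|\Sigma_\infty|=0$. Summing \eqref{poinc} over balls of radius comparable
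to $s$ and letting $j\to\infty$, we get
\begin{equation}\label{hardy}
\frac1s\int_{B(0,\rho)\cap\{\delta_\infty<s\}}|V|
\leq C\int_{B(0,\rho+1)\cap\{\delta_\infty<Cs\}}|\nabla V|\longrightarrow0
\quad\mbox{as }s\to0 .
\end{equation}
For large $j$, a closed ball disjoint from $\Sigma_\infty$ lies either inside $\Omega_j$ or
outside it. By the hypothesis on atoms, and since $V_j=0$ outside $\Omega_j$, we have
$\nabla^2V=0$ in such a ball. Thus $V$ is affine on each component of
$\R^n\setminus\Sigma_\infty$.

Let $D$ be a component on which $V$ equals an affine function $a\not\equiv0$. Multiply
$\one_DV$ by $\min\{1,(\delta_\infty/s-1)_+\}$ and let $s\to0$. By \eqref{hardy}, this shows
that $\one_Da\in W^{1,1}_{\rm loc}(\R^n)$. If $a(z)\neq0$ for some $z\in\partial D$, then
$\one_D$ belongs to $W^{1,1}$ near $z$, so it equals $1$ a.e.\ there. This contradicts
\eqref{mink} and \eqref{hardy}. Hence $\partial D\subset\{a=0\}$, and $\partial D$ lies in a
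hyperplane $\Pi$.

It follows that either $D$ contains both open half-spaces bounded by $\Pi$, or $D$ equals
one of them. In the first case $V=a$ a.e.\ in $\R^n$, and we are done. In the second case
$\Pi\subset\Sigma_\infty$, so $\delta_j\to0$ uniformly on $\Pi\cap B(0,1/\kappa)$. Since the
cubes are bad, $\Pi$ does not meet $B(0,3)$. As $0\notin D$, neither does $D$. Therefore,
if the first case never occurs, $V=0$ a.e.\ in $B(0,3)$.
\end{proof}

\section{Gradient bounds without a maximum principle}\label{S-3}

In this section and the next, $\kappa$ is fixed and constants may depend on it. We assume
that layers $\F_0,\dots,\F_{N_*}$ as in Lemma~\ref{L-layers} exist. We will reach a
contradiction for suitable $N_*$ and $\tau$. By Lemma~\ref{L-layers} and
Lemma~\ref{L-bad}(i), this proves uniform rectifiability.

All hypotheses are invariant under translations and dilations, so we take $x_{Q_0}=0$ and
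$\ell(Q_0)=1$. \emph{The parameter $\tau$ is chosen last.} Every statement is made for
$\tau$ small enough in terms of the other parameters, and $o(1)$ denotes a quantity which
tends to zero with $\tau$, uniformly, when those parameters are fixed.

Let $F^*$ be the set of $x\in F$ such that
\begin{equation}\label{dense}
\sigma(F\cap\Delta(x,r))\geq\tfrac34\sigma(\Delta(x,r))\quad\mbox{for }0<r\leq\tau^{1/2}.
\end{equation}
By \eqref{thin} and the maximal theorem, $\sigma(Q_0\setminus F^*)=o(1)$. The local scale
of the $j$-th layer is the positive $1$-Lipschitz function
\[
d_j(y):=\min_{Q\in\F_j}\big(\ell(Q)+|y-x_Q|\big),\qquad y\in\R^n .
\]
Property (1) in Lemma~\ref{L-layers} shows that, for $i<j$ and $x\in Q\in\F_j$,
\begin{equation}\label{scales}
\ell(Q)\leq\tau d_i(x_Q),\qquad d_j(x)\leq2\ell(Q)\leq4\tau d_i(x).
\end{equation}
For a positive measure $m$ we set
\[
\PP m(x,r):=\int\frac{r\,dm(y)}{(r+|x-y|)^n},\qquad\MM m(x):=\sup_{0<r\leq1}\PP m(x,r).
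\]
The usual covering argument gives
\begin{equation}\label{maximal}
\sigma(\{x\in Q_0:\MM m(x)>t\})\leq\frac Ct\int(1+|y|)^{1-n}\,dm(y).
\end{equation}

The following proposition replaces the classical bound for the Green function in terms of
harmonic measure.

\begin{proposition}\label{P-slope}
There are constants $J_0\in\mathbb N$ and $C$ with the following property. Let
$\Lambda\geq1$, $j+J_0\leq N_*$ and $W\in\G(L)$. Suppose that
\[
LW=\nu+\sum_{i>j+J_0}\ \sum_{Q\in\F_i}\beta_Q,
\]
where each $\beta_Q$ is a measure carried by $B(x_Q,\Lambda\ell(Q))$ with
$\int d\beta_Q=0$. Set $m:=|\nu|+(\Lambda\tau)^{1/2}\sum|\beta_Q|$. Then
\begin{equation}\label{slope}
\avint_{B(x_0,r_0)}|\nabla W|\leq C\,\PP m(x_0,r_0)\quad
\mbox{if }x_0\in F^*\mbox{ and }d_j(x_0)\leq r_0\leq\tau^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $d:=d_{j+J_0}$ and $\Delta_0:=\Delta(x_0,r_0)$, and set
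\[
K(x,r):=\avint_{B(x,r)}\nabla W,\qquad K_0:=K(x_0,r_0),\qquad\alpha:=\PP m(x_0,r_0).
\]

\emph{Step 1: The oscillation of $\nabla W$.} Let $|\psi|\leq r^{-n}\one_{B(x,r)}$, and put
$U(y):=\int\psi(z)\nabla E(z-y)\,dz$ and $\rho:=r+|x-y|$. Standard kernel estimates give
\begin{equation}\label{kernel}
|U(y)|+\Big(\frac{\rho}{|y-y'|}\Big)^{1/2}|U(y)-U(y')|\leq C\rho^{1-n}
\quad\mbox{for }0<|y-y'|\leq\rho/2 .
\end{equation}
If $\int\psi=0$, the right-hand side improves to $Cr\rho^{-n}$. By Lemma~\ref{L-rep},
\begin{equation}\label{repr}
\int\psi\,\nabla W=\int U\,d\nu+\sum_Q\int\big(U(y)-U(x_Q)\big)\,d\beta_Q(y).
\end{equation}
On the support of $\beta_Q$ we have $|y-x_Q|\leq2\Lambda\tau d(y)$, by \eqref{scales}. Also,
$d(y)\leq\rho$ if $r\geq d(x)$. Taking the supremum over $\psi$ with integral zero, we obtain
\begin{equation}\label{osc}
\avint_{B(x,r)}|\nabla W-K(x,r)|\leq C\,\PP m(x,r)\qquad\mbox{for }x\in\R^n,\ r\geq d(x).
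\end{equation}
It therefore remains to prove that $|K_0|\leq C\alpha$.

\emph{Step 2: A weak-type estimate on graphs.} Define
\[
H(x,r):=|K(x,r)-K_0|+\PP m(x,r),\qquad H^*(z):=\sup_{d(z)\leq r\leq2r_0}H(z,r),
\]
with $\sup\emptyset=0$. We claim that, for every Lipschitz graph $\Gamma$ and every $t>0$,
\begin{equation}\label{weak}
\HH\big(\{z\in\Gamma\cap B(x_0,2r_0):H^*(z)>t\}\big)\leq C\alpha\,r_0^{n-1}/t .
\end{equation}
Let $B^*:=B(x_0,16r_0)$, so that $m(B^*)\leq C\alpha r_0^{n-1}$. Express $K(z,r)-K_0$ by
\eqref{repr}, with $\psi$ the difference of the two normalized indicator functions. Outside
$B(x_0,8r_0)$ we have $|U|+|y-x_0||\nabla U|\leq Cr_0|y-x_0|^{-n}$, so the points
$y\notin B^*$ contribute at most $C\alpha$.

For $y\in B^*$ we treat the two balls separately. By \eqref{kernel}, the ball $B(x_0,r_0)$
contributes at most $C\alpha$. The kernel attached to $B(z,r)$ differs from
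$\nabla E(z-y)\one_{|z-y|>r}$ by at most $Cr(r+|z-y|)^{-n}$. We use this for $\nu$, and
\eqref{kernel} for the $\beta_Q$. The result is
\begin{align*}
H^*(z)\leq{}&C\alpha+T_*(\one_{B^*}\nu)(z)+C\sup_{r>0}\frac{m(B^*\cap B(z,r))}{r^{n-1}}\\
&+C\int_{B^*}\frac{d(y)^{1/2}\,dm(y)}{(d(y)+|z-y|)^{n-1/2}} .
\end{align*}
The integral of the last term over $\Gamma$ is at most $Cm(B^*)$. Thus \eqref{weak} follows
from Theorem~\ref{T-CMM}.

\emph{Step 3: A cone condition.} Put $\lambda:=|K_0|$ and assume, seeking a contradiction,
that $\lambda>C_1\alpha$. We will fix a small $c_1>0$, and then a large $C_1$.

Let $x\in F\cap\Delta_0$. Then $d(x)\leq8\tau r_0$, by \eqref{scales}. By \eqref{osc}, we have
$H(x,r)\leq C\alpha<c_1\lambda$ for $r_0\leq r\leq8r_0$. Let $Z$ be the set of
$x\in F\cap\Delta_0$ such that $H(x,r)\geq c_1\lambda$ for some $r\in[d(x),r_0]$. For $x\in Z$
let $t(x)$ be the largest such $r$. For $x\in G:=(F\cap\Delta_0)\setminus Z$ let $t(x):=d(x)$.

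Let $x\in F\cap\Delta_0$ and $y\in\Delta_0$, with $r:=|x-y|\geq t(x)$. Then
$H(x,4r)<c_1\lambda$. Apply \eqref{trace} to $W(z)-K(x,4r)z$, and use $\Tr W=0$ and
\eqref{osc}. This yields an affine function $a$ with
\[
\nabla a=K(x,4r)\quad\mbox{and}\quad\int_{\Delta(x,2r)}|a|\,d\sigma\leq Cc_1\lambda r^n .
\]
Given $s\in(0,1)$, each of $\Delta(x,sr)$ and $\Delta(y,sr)$ therefore contains a point where
$|a|\leq Cs^{1-n}c_1\lambda r$. Consequently,
\[
|K_0(x-y)|\leq\big(c_1+4s+Cs^{1-n}c_1\big)\lambda r .
\]
The real or imaginary part of some row of $K_0$ has length at least $\lambda/\sqrt{2M}$. Let
$e$ be the unit vector in its direction. Choosing first $s$ and then $c_1$ small, we get
\begin{equation}\label{cone}
|e\cdot(x-y)|\leq\tfrac12|x-y|\quad\mbox{if }x,y\in F\cap\Delta_0
\mbox{ and }|x-y|\geq\min\{t(x),t(y)\}.
\end{equation}

\emph{Step 4: Conclusion.} Choose disjoint balls $B(x_i,t_i)$, with $x_i\in Z$ and
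$t_i=t(x_i)$, whose fivefold dilates cover $Z$. By \eqref{cone}, their centers lie on a
Lipschitz graph $\Gamma$. If $z\in B(x_i,t_i)$, then $2t_i\geq d(z)$, and \eqref{osc} gives
$c_1\lambda\leq H(x_i,t_i)\leq CH(z,2t_i)$. Hence, by \eqref{weak},
\[
\sigma(Z)\leq C\sum_i\HH(\Gamma\cap B(x_i,t_i))
\leq\frac{C\alpha r_0^{n-1}}{c_1\lambda}\leq\frac14\sigma(\Delta_0),
\]
provided $C_1$ is large. By \eqref{dense}, it follows that
$\sigma(G)\geq\frac12\sigma(\Delta_0)$.

Now take a maximal subset of $G$ whose distinct points satisfy
$|x-y|\geq\min\{d(x),d(y)\}$. By \eqref{cone} it lies on a Lipschitz graph $\Gamma'$, and
each $x\in G$ is within distance $d(x)$ of it. Let $x\in G$ and $j<i<j+J_0$, and let $Q$ be
the cube of $\F_i$ containing $x$. By \eqref{scales}, $d(x)\leq\ell(Q)\leq r_0$. So $Q$ is
one of the cubes counted in Lemma~\ref{L-bad}(ii) for $\Gamma'$. This gives
$(J_0-1)\sigma(G)\leq Cr_0^{n-1}$, which is false if $J_0$ is large.
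\end{proof}

A {\tt $\Lambda$-load} at level $i\geq1$ is a sum $g_i=\sum_{Q\in\F_i}g_Q$, where $g_Q$ is a
$\Lambda$-atom for $Q$. We write $\overline g_i:=\sum_Q|g_Q|$. Clearly
$\|g_i\|_*\leq C_\Lambda$. If $x\in\Sigma$ and $U_Q$ meets $B(x,\rho)$, then
$Q\subset\Delta(x,C_\Lambda\rho)$ and $d_i(x)\leq C_\Lambda\rho$. Therefore
\begin{equation}\label{loadP}
\PP\overline g_i(x,r)\leq C_\Lambda\min\{1,r/d_i(x)\},\qquad x\in\Sigma,\quad r>0 .
\end{equation}
A measure is {\tt balanced} at level $k$ if it is carried by the cubes of $\F_k$ and has
integral zero over each of them.

\begin{corollary}\label{C-point}
Let $W\in\G(L)$ and $LW=\sum_{i\in S}g_i+\nu+\beta$. Here $g_i$ is a $\Lambda$-load at level
$i$, the set $S$ may be empty, and $\beta$ is balanced at a level $k>b+J_0$. Set
$m:=\nu^*+(\Lambda\tau)^{1/2}|\beta|$. If $x\in F^*$ and $X\in\Omega$ satisfy
\begin{equation}\label{saw}
|X-x|+d_b(x)\leq12\Lambda^2\delta(X)\quad\mbox{and}\quad\delta(X)\leq2\Lambda\tau,
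\end{equation}
then $|\nabla W(X)|\leq C_\Lambda(1+\MM m(x))$.
\end{corollary}

\begin{proof}
Let $r:=13\Lambda^2\delta(X)$, and let $j\leq b$ be the least index with $d_j(x)\leq r$. Apply
Proposition~\ref{P-slope} to $B(x,r)$. In doing so, we add the loads with $i\leq j+J_0$ to
$\nu$, and count the remaining atoms among the $\beta_Q$. By \eqref{loadP} and
\eqref{scales}, the first group of loads contributes at most $C_\Lambda(J_0+3)$, and the
second contributes $o(1)$. Thus the mean of $|\nabla W|$ over $B:=B(X,\delta(X)/4)$ is at
most $C_\Lambda(1+\MM m(x))$. Moreover,
\[
\delta(X)\|LW\|_{L^\infty(B)}\leq C_\Lambda+C\delta(X)^{1-n}\nu^*\big(B(X,\delta(X)/8)\big)
\leq C_\Lambda(1+\MM m(x)).
\]
Now use \eqref{interior}.
\end{proof}

\section{Proof of the main results}\label{S-4}

We keep the setting of \S\ref{S-3}, and we assume the hypotheses of either
Theorem~\ref{T-D} or Theorem~\ref{T-C}.

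For $P\in\D$ and $s\in(0,1/2)$, fix a Lipschitz function $\eta_P:\R^n\to[0,1]$ with
$|\nabla\eta_P|\leq C/(s\ell(P))$ and
\begin{equation}\label{eta}
\eta_P=1\mbox{ where }\dist(\cdot,P^s)\leq\tfrac s4\ell(P),\qquad
\eta_P=0\mbox{ where }\dist(\cdot,P^s)\geq\tfrac s3\ell(P).
\end{equation}
It is supported in $B(x_P,2\ell(P))$ and vanishes on $\Sigma\setminus P$. Disjoint cubes
give disjoint supports.

The hypotheses of the two theorems are used only in the next proposition.

\begin{proposition}\label{P-bal}
For every $\Lambda\geq1$ and $\eps\in(0,1)$ there is an integer $N\geq1/\eps$, and for every
$q\in\mathbb N$ there is $n_0=n_0(\Lambda,\eps,q)$, with the following property. Let
$I\subset\{1,\dots,N_*\}$ have $n_0$ elements, and for $i\in I$ let $g_i$ be a
$\Lambda$-load at level $i$. Then there are indices $i_1<\dots<i_{N+1}$ in $I$ with
$i_{t+1}-i_t>q$, and there is $W\in\G(L)$, such that
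\begin{equation}\label{bal}
LW=\sum_{t=1}^Ng_{i_t}+\nu+\beta,\qquad\|\nu\|_*\leq\eps N,\qquad\|\beta\|_*\leq C_\Lambda N,
\end{equation}
where $\beta$ is balanced at level $i_{N+1}$. The same is true for $L^\top$.
\end{proposition}

It matters that $N$ does not depend on $q$. In both proofs below, $\eps'>0$ is small in
terms of $\eps$ and $\Lambda$.

\begin{proof}[Proof when $L^\top$ satisfies \eqref{WC}]
Take any indices with the required gaps, and let $g:=\sum_{t\leq N}g_{i_t}$. If
$L^\top u=0$ and $|u|\leq1$ in $\Omega$, then $\delta|\nabla u|\leq C$. Splitting each $U_Q$
according to whether $\delta|\nabla u|\leq\eps'$, we get from \eqref{WC} that
\begin{equation}\label{dual}
\Big|\int g\cdot u\Big|\leq\sum_{t=1}^N\sum_{Q\in\F_{i_t}}\int_{U_Q}|\nabla u|
\leq C_\Lambda(\eps'N+C_{\eps'})\leq2C_\Lambda\eps'N,
\end{equation}
once $N$ is large.

Consider the measures $\phi=h\sigma+h'dX$ with $\int d\phi=0$, where $h,h'$ are bounded and
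compactly supported and $h'=0$ in $\Omega$. Their potentials $u=E^\top*\phi$ are continuous
in $\R^n$, vanish at infinity, and satisfy $L^\top u=0$ in $\Omega$. By \eqref{dual} and the
Hahn--Banach theorem, there is a measure $\nu_0$ on $\overline\Omega$, of total variation at
most $2C_\Lambda\eps'N$, such that $g+\nu_0$ annihilates all these potentials. Let $\nu$
agree with $\nu_0$ on $\Sigma$ and have the density
\[
\nu(Z):=\int_\Omega\delta(Y)^{-n}\,\Psi^\top\Big(\frac{Z-Y}{\delta(Y)}\Big)\,d\nu_0(Y)
\]
in $\Omega$. Then $\nu^*(\R^n)\leq C|\nu_0|(\overline\Omega)\leq\eps N$. By \eqref{mean}, the
measure $\Phi:=g+\nu$ still annihilates the potentials. Set
\[
W(x):=\int\Big[E(x-y)-\avint_{B(y,1)}E\Big]\,d\Phi(y).
\]
Then $W\in W^{1,1}_{\rm loc}$, $LW=\Phi$, and the mean of $|\nabla W|$ over $B(0,R)$ is
$O(R^{1-n})$. Mollifying $\phi$, using Fubini's theorem, and passing to the limit gives
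\[
\int\Tr W\cdot h\,d\sigma+\int W\cdot h'\,dX=\int(E^\top*\phi)\cdot d\Phi=0 .
\]
So $\Tr W$ and $W|_{\R^n\setminus\Omega}$ are a.e.\ equal to one and the same constant.
After subtracting it, $W\in\G(L)$ and \eqref{bal} holds with $\beta=0$.
\end{proof}

\begin{proof}[Proof when $L$ is strongly elliptic and $(D_p)$ is solvable for $L^\top$]
Let $u_\phi$ denote the solution for $L^\top$ with datum $\phi$, and let $p'$ be the
conjugate exponent of $p$. Let $W_i\in\dot W^{1,2}_0(\Omega)$ solve $LW_i=g_i$ in $\Omega$,
and extend it by zero. In view of \eqref{poinc}, it satisfies \eqref{class}. For
$\phi\in\mathscr C_0^\infty(\R^n)$, the weak formulations of the two problems give
$\langle LW_i,\phi\rangle=\int g_i\cdot(\phi-u_\phi)$. By interior estimates,
\begin{equation}\label{UQ}
\int_{U_Q}|\nabla u_\phi|\leq C_\Lambda\int_QM_\sigma(\NN u_\phi)\,d\sigma,
\end{equation}
where $M_\sigma$ is the Hardy--Littlewood maximal operator on $\Sigma$. Hence, by
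\eqref{Dp}, there is $f_i\in L^{p'}(\sigma)$ with
\begin{equation}\label{fi}
LW_i=g_i+f_i\sigma,\qquad\int f_i\cdot\phi\,d\sigma=-\int g_i\cdot u_\phi,\qquad
\|f_i\|_{L^{p'}(\sigma)}\leq C_\Lambda .
\end{equation}
In particular, $W_i\in\G(L)$.

Let $\EE_j$ replace a function by its mean on each cube of $\F_j$, and leave it unchanged
elsewhere. These are conditional expectations for an increasing filtration. We claim that
\begin{equation}\label{meanzero}
\|\EE_{i-1}f_i\|_{L^{p'}(\sigma)}=o(1).
\end{equation}
Take $s=\tau^{1/2}$ in \eqref{eta}. By duality and density, it suffices to show that
$\int g_i\cdot u_\phi=o(1)$ when $\|\phi\|_{L^p(\sigma)}\leq1$ and $\phi$ equals a constant
$c_P$ on $\{\eta_P=1\}$ for each $P\in\F_{i-1}$. Write $u=u_\phi$.

The cubes of $\F_i$ which meet no $P^s$ have total measure $o(1)$. Their contribution is
$o(1)$, by \eqref{UQ} and H\"older's inequality. For the others, cover each $P^s$ by balls
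$B=B(z,r)$ with $r=s\ell(P)/100$, whose centers form an $r$-separated subset of $P^s$. On
$16B$ the function $w:=(u-c_P)\one_\Omega$ agrees with an element of
$\dot W^{1,2}_0(\Omega)$. Caccioppoli's inequality holds for $w$, by \eqref{LH} and
Plancherel's theorem. The usual interpolation and iteration improve it to
\[
r\Big(\avint_{2B}|\nabla w|^2\Big)^{1/2}\leq C\avint_{4B}|w|
\leq C\avint_{\Delta(z,12r)}(\NN u+|\phi|)\,d\sigma .
\]
If $Q\in\F_i$ meets $B$, then $\ell(Q)\leq100\tau^{1/2}r$ and $U_Q\subset2B$. The union of
these $U_Q$ has volume at most $C_\Lambda\tau^{1/2}r^n$. By the Cauchy--Schwarz inequality,
\[
\sum_{Q\in\F_i,\ Q\cap B\neq\emptyset}\int_{U_Q}|\nabla u|
\leq C_\Lambda\tau^{1/4}\int_{\Delta(z,12r)}(\NN u+|\phi|)\,d\sigma .
\]
Summing over $B$ and $P$ and using \eqref{Dp} proves \eqref{meanzero}.

Next, by \eqref{fi}, there is $T=T(\Lambda,\eps')$ such that
$f_i':=f_i\one_{Q_0\cap\{|f_i|\leq T\}}$ satisfies $\|f_i-f_i'\|_{L^1(Q_0)}\leq\eps'$. Fix
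$N\geq1/\eps$ with $T\sqrt N\leq\eps'N$.

We choose sets $I=I_0\supset I_1\supset\dots\supset I_N$ as follows. Let $i_t$ be the second
smallest element of $I_{t-1}$. Divide the elements of $I_{t-1}$ exceeding $i_t+q$ into more
than $\sigma(Q_0)(T/\eps')^2$ consecutive blocks of nearly equal size. Since martingale
differences are orthogonal, one of these blocks, which we call $I_t$, satisfies
\[
\|(\EE_k-\EE_{a_t})f'_{i_t}\|_{L^2(\sigma)}\leq\eps'\quad\mbox{for all }k\in I_t,
\quad\mbox{where }a_t:=\min I_t .
\]
This can be done $N$ times if $n_0$ is large. Put $i_{N+1}:=k:=a_N$. By \eqref{meanzero},
\[
\big\|\EE_kf_{i_t}-(\EE_{a_t}-\EE_{i_t-1})f'_{i_t}\big\|_{L^1(Q_0)}\leq C\eps'+o(1).
\]
Since $a_t\leq i_{t+1}-1$, the functions $(\EE_{a_t}-\EE_{i_t-1})f'_{i_t}$ are mutually
orthogonal. So their sum has $L^1$ norm at most $CT\sqrt N\leq C\eps'N$. Outside $Q_0$ we have
$\EE_kf_{i_t}=\EE_{i_t-1}f_{i_t}$, which is $o(1)$ in $L^{p'}(\sigma)$, while
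$(1+|y|)^{1-n}\in L^p(\sigma)$. Therefore \eqref{bal} holds with
\[
W:=\sum_{t=1}^NW_{i_t},\qquad\nu:=\sum_{t=1}^N(\EE_kf_{i_t})\,\sigma,\qquad
\beta:=\sum_{t=1}^N(f_{i_t}-\EE_kf_{i_t})\,\sigma .\qedhere
\]
\end{proof}

Our next step shows that every potential is almost affine across $\Sigma$ on many layers.

\begin{proposition}\label{P-quiet}
For every $A\geq1$ and $\theta\in(0,1)$ there is $q=q(A,\theta)\in\mathbb N$ with the
following property. Let $V\in\G(L^\top)$ and $\|L^\top V\|_*\leq A$. Then among any $q$
consecutive indices in $\{1,\dots,N_*\}$ there is $j$ such that the cubes of $\F_j$ which
are not $\theta$-quiet for $V$ have total measure at most $\theta$.
\end{proposition}

\begin{proof}
In this proof $c',C'$ may depend on $A$ and $\theta$, but not on the numbers $\eps$ and $N$
which appear below. Put $\mu:=L^\top V$. By \eqref{maximal}, there is $\lambda=\lambda(A,\theta)$
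such that
\[
G_1:=\{x\in F^*:\MM\mu^*(x)\leq\lambda\}\quad\mbox{satisfies}\quad
\sigma(Q_0\setminus G_1)\leq\theta/(8n).
\]
Suppose $Q\in\F_i$ meets $G_1$, where $1\leq i\leq N_*-J_0$. Apply
Proposition~\ref{P-slope} to $L^\top$, with $\nu=\mu$. It shows that \eqref{growth} holds for
$L^\top$, with constant $C\lambda$, in the range
$\ell(Q)\leq\rho\leq\frac12\tau^{-1/2}\ell(Q)$. Let $\Lambda=\Lambda(A,\theta)$ be given by
Lemma~\ref{L-compact} for $\kappa,C\lambda,\theta$.

Let $\eps>0$ be small. Take $N$ and $n_0=n_0(\Lambda,\eps,J_0)$ from
Proposition~\ref{P-bal}, and set $q:=nn_0+J_0$. Suppose the conclusion fails for $q$
consecutive indices, and discard the last $J_0$ of them. For each remaining $i$, the cubes
of $\F_i$ which meet $G_1$ and are not $\theta$-quiet have total measure at least $\theta/2$.

By Lemma~\ref{L-compact} and the pigeonhole principle, there are $k\in\{1,\dots,n\}$ and a
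set $I$ of $n_0$ indices with the following property. For each $i\in I$, some cubes
$Q\in\F_i$, of total measure at least $\theta/(2n)$, carry $\Lambda$-atoms $g_Q$ with
\begin{equation}\label{detect}
\int g_Q\cdot\partial_kV\geq\ell(Q)^{n-1}/\Lambda .
\end{equation}
Set $g_Q:=0$ for the other cubes. Apply Proposition~\ref{P-bal} to these loads, obtaining
$W\in\G(L)$ with $LW=g+\nu+\beta$ and $g=\sum_{t\leq N}g_{i_t}$. Let $b:=i_N$ and
$m:=\nu^*+(\Lambda\tau)^{1/2}|\beta|$. By \eqref{bal} and \eqref{maximal},
\[
G:=\{x\in G_1:\MM m(x)\leq C'\eps N\}\quad\mbox{satisfies}\quad
\sigma(Q_0\setminus G)\leq\theta/(4n).
\]

We now cut off to a sawtooth region above $G$. With $\zeta(r):=\min\{1,(2-r)_+\}$, define
\[
h(X):=\inf_{x\in G}\big(|X-x|+d_b(x)\big),\qquad
\chi:=\zeta\Big(\frac{h}{4\Lambda^2\delta}\Big)\,\zeta\Big(\frac{\delta}{\Lambda\tau}\Big)\,
\one_\Omega .
\]
The function $\chi$ is Lipschitz and compactly supported in $\Omega$. Each $X\in\supp\chi$
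satisfies \eqref{saw} for some $x\in G$. Since $\eps N\geq1$, Corollary~\ref{C-point} gives
\begin{equation}\label{bounds}
|\nabla V|\leq C'\quad\mbox{and}\quad|\nabla W|\leq C'\eps N\quad\mbox{on }\supp\chi .
\end{equation}

We also have $\int|\nabla\chi|\leq C'$. Indeed, $|\nabla\chi|\leq C/\delta$, and $\nabla\chi$
is supported in the part of $B(0,2)$ where $\Lambda\tau\leq\delta\leq2\Lambda\tau$ or
$4\Lambda^2\delta\leq h\leq8\Lambda^2\delta$. The integral of $1/\delta$ over the first set is
bounded. If $X$ is in the second set, then $h(z)\approx\Lambda^2\delta(X)$ for all
$z\in\Sigma\cap B(X,2\delta(X))$. Write
$\delta(X)^{-1}\approx\delta(X)^{-n}\sigma(B(X,2\delta(X)))$ and use Fubini's theorem to bound
the integral over that set.

The bilinear Rellich identity
\begin{align*}
\partial_kV\cdot LW+L^\top V\cdot\partial_kW
={}&\partial_r(\partial_kV\cdot A_{rs}\partial_sW)+\partial_s(\partial_rV\cdot A_{rs}\partial_kW)\\
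&-\partial_k(\partial_rV\cdot A_{rs}\partial_sW)
\end{align*}
holds in $\Omega$. Integrate it against $\chi$. Since $\beta$ is carried by $\Sigma$,
\eqref{bounds} yields
\begin{equation}\label{upper}
\Big|\int\chi\,g\cdot\partial_kV\Big|\leq\int\chi|\nabla V|\,d|\nu|+\int\chi|\nabla W|\,d|\mu|
+C\int|\nabla\chi||\nabla V||\nabla W|\leq C'\eps N .
\end{equation}

On the other hand, if $Q\in\F_{i_t}$ meets $G$ and $t\leq N$, then $\chi=1$ on $U_Q$. In each
of these layers, the cubes which meet $G$ and satisfy \eqref{detect} have total measure at
least $\theta/(4n)$. So the cubes meeting $G$ contribute at least $c'N$ to
$\int\chi\,g\cdot\partial_kV$.

Now let $Q$ be disjoint from $G$, with $U_Q\cap\supp\chi\neq\emptyset$. Then
$c\ell(Q)\leq h\leq C'\ell(Q)$ on a surface ball $\Delta(x_Q,c\ell(Q))\subset Q$. These
surface balls therefore have overlap at most $C'$. Hence all such cubes together have
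measure at most $C'$, and by \eqref{bounds} their contribution is at most $C'$ in modulus.

Comparing with \eqref{upper}, we get $c'N\leq C'(1+\eps N)\leq2C'\eps N$. This is false for
small $\eps$.
\end{proof}

We also need bounded null-solutions which oscillate along a given layer. Set
\[
\omega_Q(y):=\frac{\ell(Q)}{\ell(Q)+|y-x_Q|}.
\]

\begin{lemma}\label{L-test}
There are constants $\Lambda_0$ and $c_0>0$ with the following property. For each $i\geq1$
there are a subfamily $\F_i'\subset\F_i$, a $\Lambda_0$-load $g_i$ at level $i$, and
functions $u_Q$, $Q\in\F_i'$, such that:
\begin{enumerate}
\item[(1)] $\int u_Q\cdot d(L^\top V)=0$ for every $V\in\G(L^\top)$;
\item[(2)] $|u_Q|\leq C\omega_Q^n$, and
$|u_Q(y)-u_Q(y')|\leq C\omega_Q(y)^n(|y-y'|/d_i(y))^{1/2}$ whenever $|y-y'|\leq d_i(y)/2$;
\item[(3)] $\sum_{Q\in\F_i'}\omega_Q(y)^{n-1/2}\leq C(1+|y|)^{1-n}$ for all $y\in\R^n$;
\item[(4)] ${\rm Re}\sum_{Q\in\F_i'}\int g_i\cdot u_Q\geq c_0$, and
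$|\int g_i\cdot u_Q|\leq C\sigma(Q)$ for each $Q\in\F_i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Q$, and rescale for the moment so that $\ell(Q)=1$. Pick $c$-separated points
$y_1,\dots,y_{n+2}\in Q$. For a small $r>0$, let $\sigma_a$ be the normalized restriction of
$\sigma$ to $\Delta(y_a,r)$. By linear dependence there are real numbers $b_a$, with
$\max|b_a|=1$, such that $\sum b_a\sigma_a$ annihilates all affine functions. Fix a unit
vector $e\in\mathbb C^M$ and set $u_Q:=E*(\sum b_a\sigma_a)e$.

Then (1) follows from Lemma~\ref{L-rep}. Property (2) follows from the vanishing moments,
the H\"older continuity of single layer potentials, and the inequality
$\ell(Q)+|y-x_Q|\geq d_i(y)$.

Let $B$ be a ball of radius $1/(4C_0)$ with $4B\subset\Omega\cap B(x_Q,1)$. The function
$\sum b_aE(\cdot-y_a)e$ is real-analytic and nonconstant in the connected set
$\R^n\setminus\{y_1,\dots,y_{n+2}\}$. By compactness of the set of parameters
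$(b_a,y_a,B)$, the norm of its gradient in $L^2(B)$ is bounded below. The same is then true
for $u_Q$, if $r$ is a small enough constant. In \eqref{atom}, take for $H$ a small negative
multiple of $\overline{\nabla u_Q}$ times a cut-off function supported in $2B$. Undoing the
rescaling, we get a $\Lambda_0$-atom $g_Q$ with $\int g_Q\cdot u_Q\geq c\sigma(Q)$.

Let $\F_i'$ consist of the $Q\in\F_i$ for which
\[
\sum_{P\in\F_i,\ \ell(P)\geq\ell(Q)}\omega_P(x_Q)^{n-1/2}\leq C_2 .
\]
Since $\int\omega_P^{n-1/2}d\sigma\leq C\sigma(P)$, Chebyshev's inequality shows that these
cubes cover half of $Q_0$ when $C_2$ is large.

For $|y|\geq2$, property (3) is immediate. Otherwise, let $Q_*$ minimize
$\rho_Q:=\ell(Q)+|y-x_Q|$ over $\F_i'$, and let $\rho_*$ be the minimum. If
$\ell(Q)\geq\rho_*$, then $\omega_Q(y)\leq2\omega_Q(x_{Q_*})$, so these cubes contribute at
most $C$. The others contribute at most $\rho_*^{1/2}\sum\ell(Q)^{n-1}\rho_Q^{1/2-n}$. This is
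bounded, because the cubes with $\rho_Q\leq t$ are disjoint subsets of $B(y,t)$.

Finally, multiply each pair $(u_Q,g_Q)$ by an independent random sign, and set
$g_i:=\sum_{Q\in\F_i'}g_Q$. The expectation of the sum in (4) is
$\sum\int g_Q\cdot u_Q\geq c_0$, so some choice of signs gives the first part of (4). The
second part follows from (2) and \eqref{loadP}.
\end{proof}

We can now carry out the upcrossing argument.

\begin{proof}[Proof of Theorems~\ref{T-D} and \ref{T-C}]
As explained at the start of \S\ref{S-3}, it suffices to reach a contradiction for suitable
$N_*$ and $\tau$. The parameters are chosen in the order
\[
\eps,\quad N,\quad s,\quad\theta,\quad q,\quad N_*,\quad\tau,
\]
and the constants $C$ below depend on none of them. Given a small $\eps$, take $N$ from
Proposition~\ref{P-bal} with $\Lambda=\Lambda_0$. Any measure as in \eqref{bal} then has
norm at most $A:=CN$. Given small $s$ and $\theta$, take $q=q(A,\theta)$ from
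Proposition~\ref{P-quiet}, and let $N_*:=n_0(\Lambda_0,\eps,q)$.

Apply Proposition~\ref{P-bal} to $L^\top$ and the loads of Lemma~\ref{L-test}. We obtain
$V\in\G(L^\top)$ with
\[
\Phi:=L^\top V=\sum_{t=1}^Ng_{i_t}+\nu+\beta,\qquad\|\nu\|_*\leq\eps N,\qquad\|\Phi\|_*\leq A .
\]
For $1\leq t\leq N$, Proposition~\ref{P-quiet} gives $j_t$, with $i_t<j_t<i_{t+1}$, such that
the cubes of $\F_{j_t}$ which are not $\theta$-quiet for $V$ have total measure at most
$\theta$. Let $\mathcal Q_t$ be the family of $\theta$-quiet cubes in $\F_{j_t}$. With
$\eta_P$ as in \eqref{eta}, set
\[
\zeta_t:=\sum_{P\in\mathcal Q_t}\eta_P,\qquad\chi_t:=\zeta_1\cdots\zeta_t,\qquad\chi_0:=1 .
\]
By \eqref{scales}, $\zeta_t$ vanishes on the support of $g_i$ whenever $i<j_t$.

Call $Q\in\F'_{i_t}$ \emph{active} if, for each $t'<t$, there is $P\in\mathcal Q_{t'}$ with
$x_Q\in P^s$. By \eqref{thin}, the remaining cubes of $\F'_{i_t}$ have total measure at most
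$N(\theta+Cs^\gamma)$. Define
\[
v_t:=\sum_{Q\in\F'_{i_t}\ {\rm active}}u_Q,\qquad U_t:=(1-\zeta_t)\,v_t .
\]
If $\chi_{t-1}(y)\neq1$, then $\omega_Q(y)\leq4\tau/s$ for each active $Q\in\F'_{i_t}$. Hence,
by parts (2) and (3) of Lemma~\ref{L-test},
\begin{equation}\label{vt}
|v_t(y)|\leq C(1+|y|)^{1-n},\qquad(1-\chi_{t-1}(y))\,|v_t(y)|\leq o(1)\,(1+|y|)^{1-n}.
\end{equation}
We have $|U_t|\leq(\chi_{t-1}-\chi_t)|v_t|+(1-\chi_{t-1})|v_t|$, and the differences
$\chi_{t-1}-\chi_t$ telescope. This gives the key bound
\begin{equation}\label{key}
\sum_{t=1}^N|U_t(y)|\leq C(1+|y|)^{1-n}.
\end{equation}

We evaluate $\sum_t\int U_t\cdot d\Phi$ in two ways. First, $\int v_t\cdot d\Phi=0$ by
Lemma~\ref{L-test}(1). For $P\in\mathcal Q_t$, the oscillation of $v_t$ on $\supp\eta_P$ is
$o(1)$, by Lemma~\ref{L-test}(2), (3) and \eqref{scales}. Also, with $K$ as in \eqref{quiet},
\[
\Big|\int\eta_P\,d\Phi\Big|\leq C\int|\nabla\eta_P|\,|\nabla V-K|
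\leq C\,\frac\theta s\,\sigma(P).
\]
Therefore
\begin{equation}\label{first}
\Big|\int U_t\cdot d\Phi\Big|=\Big|\sum_{P\in\mathcal Q_t}\int\eta_Pv_t\cdot d\Phi\Big|
\leq C\,\frac\theta s+o(1).
\end{equation}

Second, we pair $U_t$ with each part of $\Phi$. By \eqref{key},
$\sum_t|\int U_t\cdot d\nu|\leq C\eps N$. If $t'<t$, then $\chi_{t-1}=0$ on the support of
$g_{i_{t'}}$, so $\int U_t\cdot g_{i_{t'}}=o(1)$ by \eqref{vt}.

Next, let $Q\in\F_i$ with $i>j_t$. If $P\in\mathcal Q_t$ and $\supp\eta_P$ meets
$B(x_Q,\Lambda_0\ell(Q))$, then $\ell(Q)\leq4\tau\ell(P)$, by \eqref{scales}. Hence the
oscillation of $\zeta_t$ on this ball is $o(1)$, and so is that of $v_t$. Since atoms have
integral zero and $\beta$ is balanced, $\int U_t\cdot g_{i_{t'}}=o(1)$ for $t'>t$, and
$\int U_t\cdot d\beta=o(1)$.

Finally, $U_t=v_t$ on the support of $g_{i_t}$, so Lemma~\ref{L-test}(4) gives
\[
{\rm Re}\int U_t\cdot g_{i_t}\geq c_0-CN(\theta+s^\gamma).
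\]
Summing over $t$, comparing with \eqref{first}, and dividing by $N$, we arrive at
\[
c_0\leq C\eps+CNs^\gamma+CN\theta+C\,\frac\theta s+o(1).
\]
Choosing $\eps$, $s$, $\theta$ and $\tau$ small, in this order, gives the desired
contradiction.
\end{proof}

For each $\kappa$, the values of $N_*$ and $\tau$ found above depend only on $\kappa$, $n$,
$L$, $C_0$ and the data in \eqref{Dp} or \eqref{WC}. The same is therefore true of the
Carleson constant of the $\kappa$-bad cubes.

\section{The area function and symmetric systems}\label{S-5}

There remains to bring in the area function estimate. We do so by a localization in the
manner of Vitushkin, which again needs no maximum principle.

\begin{proposition}\label{P-area}
Let $L$ be weakly elliptic and assume \eqref{geom}. If
$\|\mathcal A(\nabla u)\|_{L^2(\sigma)}\leq C\|\NN u\|_{L^2(\sigma)}$ whenever $Lu=0$ in
$\Omega$, then $L$ satisfies \eqref{CME}.
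\end{proposition}

\begin{proof}
By scaling we may take $x=0$ and $r=1<\diam\Sigma$ in \eqref{CME}. Extend $u$ by zero to
$\R^n$. Let $\zeta\in\mathscr C_0^\infty(B(0,4))$ equal $1$ on $B(0,3)$. Then
$L(\zeta u)-\zeta Lu=\dv f_1+f_0$, with $f_0,f_1$ bounded and supported in $B(0,4)$. Let $h$
be the constant vector times $\one_{\Delta(0,1)}$ for which $\int h\,d\sigma=\int f_0$. Set
\[
w:=E*(\dv f_1+f_0-h\sigma),\qquad v:=\zeta u-w .
\]
Then $Lv=0$ in $\Omega$ and $|v(X)|\leq C(1+|X|)^{1-n}$. By Fubini's theorem and the
hypothesis,
\[
\int_{\Omega\cap B(0,1)}|\nabla v|^2\,\delta\,dX\leq C\|\mathcal A(\nabla v)\|^2_{L^2(\sigma)}
\leq C\|\NN v\|_{L^2(\sigma)}^2\leq C .
\]
The function $w$ is H\"older continuous of order $1/2$ in $\R^n$, and $Lw=0$ in
$\Omega\cap B(0,3)$. So $|\nabla w|^2\delta\leq C$ in $\Omega\cap B(0,1)$. Since $u=v+w$
there, \eqref{CME} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-main}]
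By \cite{AHMNT}, a uniform domain with uniformly rectifiable boundary is a chord-arc
domain. Thus (i) follows from Theorem~\ref{T-D}.

In (ii), the implication (a)$\Rightarrow$(b) is due to Hofmann, Martell and Mayboroda
\cite{HMM2}. Starting from the Lipschitz case in \cite{DKPV}, they prove that the area
function is bounded in $L^2$ by the nontangential maximal function for real symmetric
strongly elliptic systems with constant coefficients in the complement of a uniformly
rectifiable set. This applies to $u$ extended by zero to $\R^n\setminus\Sigma$. Next,
(b)$\Rightarrow$(c) is Proposition~\ref{P-area}, and (c)$\Rightarrow$(d) is Chebyshev's
inequality. Finally, (d)$\Rightarrow$(a) is Theorem~\ref{T-C}.
\end{proof}

\end{document}
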